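\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=2.75cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\ow}{\overline{w}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{The gradient flow for the functional determinant on closed four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
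We study the $L^2$-gradient flow of the Branson--{\O}rsted log-determinant
functionals in a conformal class, including those of the conformal Laplacian and
the squared Dirac operator.
We prove that the flow exists for all time, on every closed four-manifold and from
every initial metric, and that it converges smoothly throughout the Chang--Yang
range and on the sphere.
For the two operators above we also determine its behaviour in all non-resonant
conformal classes beyond that range: it converges unless the functional tends to
$-\infty$.
\end{abstract}
\maketitle

\section{Introduction}

Suppose $(M,g_0)$ is a closed connected Riemannian four-manifold, and let
$g=e^{2w}g_0$ be a conformal metric, both of unit volume.
Given $\gamma_1,\gamma_2,\gamma_3\in\R$, consider the energy
\[
	\cE(g) = \gamma_1\int |W_0|^2w\,dv_0
	+ \gamma_2\int \Big(\frac14wP_0w + Q_0w\Big)dv_0
	+ \frac{\gamma_3}{12}\bigg(\int R_g^2\,dv_g - \int R_0^2\,dv_0\bigg)\,.
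\]
Here $W$ is the Weyl tensor, $P$ is the Paneitz operator and
$Q=\frac1{12}(-\Delta R+R^2-3|\Ric|^2)$.
Branson and {\O}rsted \cite{BO} showed that if $A_g$ is a power of a natural
elliptic conformally covariant operator, with trivial kernel, then
$\log(\det A_g/\det A_{g_0})$ has this form.
After multiplication by a non-zero constant, both the conformal Laplacian and the
squared Dirac operator have $\gamma_2,\gamma_3>0$, with $\gamma_2/\gamma_3=6$ and
$\gamma_2/\gamma_3=132/7$ respectively.

The $L^2(dv_g)$-gradient of $\cE$ is given by the \emph{$U$-curvature}
\[
	U_g = \gamma_1|W_g|^2+\gamma_2Q_g-\gamma_3\Delta_gR_g\,,
\]
whose integral $\kappa=\int U_g\,dv_g$ is a conformal invariant.
Steepest descent among metrics of unit volume is therefore the \emph{determinant flow}
\begin{equation}
	\partial_tg = -2(U_g-\kappa)\,g\,.
\label{DF}\tag{DF}
\end{equation}

On a surface the corresponding flow is the normalised Ricci flow.
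Osgood--Phillips--Sarnak \cite{OPS}, Hamilton \cite{Ham} and Chow \cite{Chow}
showed that it takes every metric to an extremal for the determinant.
In dimension four the stationary problem is well understood.
Extremals were found by Branson--Chang--Yang \cite{BCY} on the sphere, and by
Chang--Yang \cite{CY} whenever $\gamma_2,\gamma_3>0$ and $\kappa<8\pi^2\gamma_2$.
Esposito--Malchiodi \cite{EM} proved existence and compactness of critical metrics
when $\gamma_2\ge6\gamma_3>0$ and $\kappa\notin8\pi^2\gamma_2\N$, where
$\N=\{1,2,\ldots\}$.
The question we answer is whether, as on surfaces, the gradient flow is global and
finds these metrics.

The closest earlier work is that of Brendle \cite{Br03,Br06} on the $Q$-curvature
flow, which is the case $\gamma_1=\gamma_3=0$.
He proved global existence and convergence on the sphere, and when $P_0\ge0$,
$\ker P_0=\R$ and $\int Q_0\,dv_0<8\pi^2$.
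Larger total $Q$-curvature was treated by Fardoun--Regbaoui \cite{FR}.
The opposite extreme $\gamma_1=\gamma_2=0$ was studied on Einstein backgrounds by
S.-C.~Chang \cite{SCC}.
Neither of the determinants above belongs to these cases, and we know of no previous
global existence theorem for $\gamma_2,\gamma_3>0$.

There are two obstacles.

The first is that $\cE$ has \emph{no lower bound} when $\kappa>8\pi^2\gamma_2$, as
happens for instance on hyperbolic manifolds of large volume.
The energy identity then controls neither the solution nor its velocity.

The second is that for $\gamma_3\ne0$ the operator $w\mapsto U_ge^{4w}$ is
\emph{nonlinear, with critical growth}.
Brendle estimates $\nm{P_0w}_2$ and recovers $\nm{w}_{W^{4,2}}$ by linear theory.
Here the terms $|\nabla^2w|^2$ and $|\nabla w|^2\nabla^2w$ scale exactly like
$\Delta^2w$.
Individual weak solutions of the stationary equation are smooth \cite{CGY,UV}, but
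this does not give an estimate that is uniform on bounded subsets of $W^{2,2}$.

We deal with the first obstacle by following the entropy of the volume form.
The entropy bounds everything that the energy fails to bound, and in turn it can grow
at most exponentially (Proposition \ref{Pentropy}).
For the second we prove a Liouville theorem, using an exponential weight that makes
the operator coercive for all $\gamma_2,\gamma_3>0$ (Lemma \ref{Lliouville}).
It yields an elliptic estimate of the same strength as the linear one, and the
dissipation of energy is then enough to control the velocity.

\begin{thm}
\label{T1}
Suppose $(M,g_0)$ is a closed connected four-manifold, $\gamma_1\in\R$ and
$\gamma_2,\gamma_3>0$.
Every smooth unit volume metric conformal to $g_0$ is the initial value of a unique
smooth solution of \eqref{DF}, and this solution exists for all time.
If either
\begin{itemize}
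\item $\kappa<8\pi^2\gamma_2$; or
\item $(M,g_0)$ is conformal to the round sphere,
\end{itemize}
then $g(t)$ converges in $C^\infty$ to a metric of constant $U$-curvature.
\end{thm}

No assumption is made on the Paneitz operator, the Yamabe constant or the size of the
data.
Above the threshold $8\pi^2\gamma_2$ convergence can fail, and we show that it fails
in only one way.

\begin{thm}
\label{T2}
Suppose in addition that $\gamma_2\ge6\gamma_3$, $\kappa>8\pi^2\gamma_2$ and
$\kappa\notin8\pi^2\gamma_2\N$.
Then for each solution of \eqref{DF} either
\begin{itemize}
\item $g(t)$ converges in $C^\infty$ to a metric of constant $U$-curvature; or
\item $\cE(g(t))\le C-ct$ for some $C,c>0$.
\end{itemize}
The second alternative holds for all initial metrics in a non-empty sublevel set of $\cE$.
\end{thm}

\begin{rmk}
On the sphere the limit is round if $1\le\gamma_2/\gamma_3\le24$, and so for both
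determinants, by the uniqueness theorems of Gursky \cite{G97} and Case
\cite[Theorem 1.2]{Case}.
For the conformal Laplacian $\gamma_1<0$, and Gursky \cite{G99} showed that
$\int Q_0\,dv_0<8\pi^2$ in every other conformal class of positive Yamabe constant.
Its determinant flow thus converges from \emph{every} metric of positive Yamabe constant.
\end{rmk}

\begin{rmk}
We do not treat $\gamma_2=0$, or $\gamma_2\gamma_3<0$ (the determinant of the Paneitz
operator).
For $\kappa\in8\pi^2\gamma_2\N$ we obtain global existence, but convergence only on the
sphere.
\end{rmk}

The plan of the paper is the following.
Section \ref{Sprelim} writes the flow in terms of the conformal factor.
Section \ref{Sfund} contains the entropy bound, the Liouville theorem and the
smoothing estimate, and ends with global existence (Corollary \ref{Cglobal}).
It uses a small energy estimate that is proved in Appendix \ref{Sapp}.
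In Section \ref{Sglobal} we give a criterion for convergence and complete the proof of
Theorem \ref{T1}.
Section \ref{Sresc} analyses rescalings of almost stationary metrics and proves
Theorem \ref{T2}.

\section{Preliminaries}
\label{Sprelim}

Unless indicated otherwise, derivatives, integrals, norms and balls refer to $g_0$.
Constants $C,c>0$ may depend on $g_0$ and the $\gamma_i$, and may change from line to line.
We identify $g$ with $w$, and set
\[
	a=\frac{\gamma_2}2>0\,,\quad b=6\gamma_3>0\,,\quad \ow=\int w\,,\quad
	J=\Delta w+|\nabla w|^2\,,\quad \Theta=|\nabla^2w|^2+|\nabla w|^4\,.
\]
Let $S=a(\frac23R_0g_0-2\Ric_0)-\frac b3R_0g_0$.
Since $R_ge^{2w}=R_0-6J$, the energy is
\begin{equation}
\label{Eenergy}
	\cE(w) = \frac12\int \big(a(\Delta w)^2+bJ^2+S(\nabla w,\nabla w)\big) + \int U_0w\,.
\end{equation}
The $U$-curvature transforms (see \cite{CY,EM}) by $U_ge^{4w}=N(w)+U_0$, where
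\begin{equation}
\label{Eweak}
	\int N(w)\phi = \cL_w(\phi) :=
	\int (a\Delta w+bJ)\Delta\phi + 2bJ\ip{\nabla w}{\nabla\phi} + S(\nabla w,\nabla\phi)\,.
\end{equation}
The derivative of $\cL_w(\psi)$ with respect to $w$ in the direction $\phi$ is
\begin{equation}
\label{EB}
\begin{split}
	\cB_w(\phi,\psi) = \int a\Delta\phi\,\Delta\psi
	&+ b\big(\Delta\phi+2\ip{\nabla w}{\nabla\phi}\big)\big(\Delta\psi+2\ip{\nabla w}{\nabla\psi}\big)\\
	&+ 2bJ\ip{\nabla\phi}{\nabla\psi} + S(\nabla\phi,\nabla\psi)\,.
\end{split}
\end{equation}
By Bochner's formula the third order terms in $N$ cancel, leaving
\begin{equation}
\label{EN}
	N(w) = (a+b)\Delta^2w
	+ 2b\Big(|\nabla^2w|^2-(\Delta w)^2+\Ric_0(\nabla w,\nabla w)-\dv(|\nabla w|^2\nabla w)\Big)
	- \dv(S\nabla w)\,.
\end{equation}
In particular
\begin{equation}
\label{ENrough}
	|N(w)-(a+b)\Delta^2w| \le C(1+\Theta)\,.
\end{equation}

The flow \eqref{DF} reads $w_t=\kappa-e^{-4w}(N(w)+U_0)$.
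This is a quasilinear parabolic equation, so it has a unique smooth solution on a
maximal interval $[0,T)$, and the solution extends if it is bounded in every $C^k$
(see \cite{MM}).
The volume satisfies $V'=4\kappa(V-1)$, and so remains equal to one.
From \eqref{Eenergy} and \eqref{Eweak} we have
\begin{equation}
\label{Ediss}
	\cE' = -D\,,\qquad\text{where}\quad D=\int(U_g-\kappa)^2\,dv_g\,.
\end{equation}
We will use the inequality of Adams \cite{Adams}, in the form proved on manifolds in
\cite{BCY,Fontana}:
\begin{equation}
\label{Eadams}
	\log\int e^{4(\phi-\overline\phi)} \le \frac1{8\pi^2}\int(\Delta\phi)^2 + C
	\qquad\text{for all }\phi\in W^{2,2}(M)\,.
\end{equation}

Finally, fix $r_0\le1$ smaller than a quarter of the injectivity radius.
To \emph{rescale at $(x,r)$}, where $r\le r_0$, means to pass to the function
$\tilde w(y)=w(\exp_x(ry))$ and the metric $r^{-2}g_0$.
This preserves $\int\Theta$ and multiplies $N(w)$ by $r^4$.
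As $r\to0$ the rescaled metrics converge locally smoothly to the Euclidean metric, and
$S$ converges to zero.
On $\R^4$ the symbols $N$, $\cL$ and $\cB$ refer to the Euclidean metric, with $S=0$.
We write
\[
	[w]_{p,x,r} = \inf_{c\in\R}\nm{\tilde w-c}_{W^{4,p}(B_{1/2})}\,.
\]
For $p>1$ this controls the oscillation of $w$ on $B_{r/2}(x)$.
We also fix a radial cutoff $0\le\chi\le1$ on $\R^4$, equal to one on $B_1$ and
supported in $B_2$, and put $\chi_R=\chi(\cdot/R)$ and $A_R=B_{2R}\setminus B_R$.

\section{Fundamental estimates and global existence}
\label{Sfund}

For a metric of unit volume define
\[
	X=\int\Theta\qquad\text{and}\qquad H=\int we^{4w}\,.
\]
Thus $4H$ is the entropy of $dv_g$ relative to $dv_0$.
Jensen's inequality gives $H\ge0$ and $\ow\le0$.
We begin with an estimate that does not involve the flow.

\begin{lem}
\label{Lstatic}
Suppose $g=e^{2w}g_0$ has unit volume, and let $\cE_+=\max\{\cE,0\}$. Then
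\[
	X+|\ow|+|\cE| \le C(1+\cE_++H)\,.
\]
\end{lem}
\begin{proof}
The expression $a(\Delta w)^2+bJ^2$ is a positive definite form in
$(\Delta w,|\nabla w|^2)$.
Bochner's formula gives $\nm{\nabla^2w}_2^2\le\nm{\Delta w}_2^2+C\nm{\nabla w}_2^2$.
Also $\nm{\nabla w}_2^2\le X^{1/2}$ and $|\int U_0(w-\ow)|\le CX^{1/4}$.
Therefore \eqref{Eenergy} implies
\begin{equation}
\label{Ecoercive}
	cX-C \le \cE-\kappa\ow \le C(1+X)\,.
\end{equation}
Jensen's inequality for the probability measure $dv_g$ gives
$\int\phi\,dv_g\le4H+\log\int e^\phi$ for every $\phi$.
We take $\phi=4\lambda(w-\ow)$ with $\lambda>0$, and use \eqref{Eadams} to find
\[
	4\lambda(H+|\ow|) \le 4H+\lambda^2X+C\,.
\]
So $|\ow|\le\lambda X+(H+C)/\lambda$.
Choose $\lambda$ with $|\kappa|\lambda\le c/2$ and substitute in \eqref{Ecoercive}.
This bounds $X$, then $|\ow|$, and then $|\cE|$.
\end{proof}

The bound in Lemma \ref{Lstatic} is linear in $H$.
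This is what prevents the energy from reaching $-\infty$ in finite time.

\begin{prop}
\label{Pentropy}
Suppose $w$ is a smooth determinant flow on $[0,T)$ with $\cE(0)\le A$ and $H(0)\le A$.
Then for $t\in[0,T)$
\[
	H(t)+X(t)+|\ow(t)|+\int_0^tD\,d\hat t \le C(1+A)e^{Ct}\,.
\]
\end{prop}
\begin{proof}
As the volume is constant,
\[
	H' = 4\int ww_te^{4w} = 4\kappa H-4\cL_w(w)-4\int U_0w \le C(1+H+X+|\ow|)\,.
\]
By \eqref{Ediss} we have $\cE\le A$, so Lemma \ref{Lstatic} gives $H'\le C(1+A+H)$.
Integration bounds $H$.
Lemma \ref{Lstatic} then bounds $X$, $|\ow|$ and $\int_0^tD=\cE(0)-\cE(t)$.
\end{proof}

We now have a bound in $W^{2,2}$ on finite time intervals.
This norm is critical for $N$, and to go further we must exclude bubbles.
Testing the equation with $w$ does so only for $\gamma_2>\frac32\gamma_3$ (compare
\cite[Section 2]{EM}, where test functions of the form $\psi(w)$ are used in that range).
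An exponential test function removes the restriction.

\begin{lem}
\label{Lliouville}
Suppose $w\in W^{4,p}_{\mathrm{loc}}(\R^4)$ for some $p>1$, that $N(w)=0$, and that
$\int_{\R^4}\Theta<\infty$.
Then $w$ is constant.
\end{lem}
\begin{proof}
{\bf Step 1. The means $c_R$ of $w$ over $A_R$, $R=2^k\ge1$, are bounded.}
If $\nabla^2\phi\in L^2$ and $\nabla\phi\in L^4$, then $\phi$ is approximated in these
two seminorms by compactly supported functions: subtract its mean over $A_R$, multiply
by $\chi_R$ and use the Poincar\'e inequality.
For such $\phi$ we thus have $\cL_w(\phi)=0$ and, by the Hardy and Sobolev inequalities,
\[
	\nm{\,|y|^{-1}\nabla\phi}_2+\nm{\nabla\phi}_4+\nm{\nabla^2\phi}_2 \le C\nm{\Delta\phi}_2\,.
\]
In particular $E(R)=\int_{|y|>R}|\nabla^2w|^2+|y|^{-2}|\nabla w|^2$ is finite and tends
to zero.
The Sobolev inequality on dyadic annuli gives $\nm{\nabla w}_{L^4(|y|>R)}^2\le CE(R)$.

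Take $\phi=(1-\chi_R)(w-c_R)$.
Then $\int_{A_R}|\nabla^2\phi|^2\le C(E(R)-E(2R))$, and $\cL_w(\phi)=0$ reads
\[
	(a+b)\int\Delta w\,\Delta\phi
	= -b\int|\nabla w|^2\Delta\phi-2b\int J\ip{\nabla w}{\nabla\phi} = O\big(E(R)^{3/2}\big)\,.
\]
Since $\Delta w\,\Delta\phi=(\Delta\phi)^2$ outside $A_R$, we obtain
\[
	E(2R) \le C\nm{\Delta\phi}_2^2 \le C\big(E(R)-E(2R)\big)+CE(R)^{3/2}\,.
\]
Filling the hole, there is a $\lambda<1$ with $E(2R)\le\lambda E(R)$ for all large $R$.
The claim follows because $|c_{2R}-c_R|\le CE(R)^{1/2}$.

{\bf Step 2. The weighted identity.}
Let $s=-b/(a+b)$, so that $as+b(1+s)=0$.
For $\phi=e^{sw}/s$ the integrand of $\cL_w(\phi)$ is
\begin{align*}
	&e^{sw}\Big(a\Delta w\,(\Delta w+s|\nabla w|^2)+bJ\big(J+(1+s)|\nabla w|^2\big)\Big)
	\\&\qquad= e^{sw}\Big(a(\Delta w)^2+bJ^2+\frac{ab}{a+b}|\nabla w|^4\Big)\,.
\end{align*}
The function $w$ is continuous, so we may test with $\chi_R\phi$. This gives
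\[
	\int_{B_R}e^{sw}|\nabla w|^4 \le C\int_{A_R}\Theta^{1/2}e^{sw}\big(R^{-2}+R^{-1}|\nabla w|\big)\,.
\]
By Step 1 the functions $w(R\,\cdot)$, $R=2^k$, are bounded in $W^{2,2}(A_1)$.
Trudinger's inequality therefore gives $R^{-4}\int_{A_R}e^{4sw}\le C$.
By H\"older's inequality the right hand side above is at most
$C(\int_{A_R}\Theta)^{1/2}$, which tends to zero.
\end{proof}

Let $\varepsilon_0$ be the constant of Lemma \ref{Lsmall}.
A rescaling argument now upgrades that lemma from small energy to bounded energy.

\begin{prop}
\label{Plocal}
Let $p\in\{\frac43,2\}$ and $A\ge1$.
There exist $\delta\in(0,\frac14)$ and $C$, depending on $A$, with the following property.
Suppose $w$ is smooth, $r\le r_0$, and
\[
	\int_{B_r(x)}\Theta\le A\,,\qquad r^{4-4/p}\nm{N(w)}_{L^p(B_r(x))}\le A\,.
\]
Then $\int_{B_{\delta r}(z)}\Theta\le\varepsilon_0$ for all $z\in B_{r/2}(x)$, and
$[w]_{p,x,r}\le C$.
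\end{prop}
\begin{proof}
The second conclusion follows from the first by Lemma \ref{Lsmall} and a covering.
Suppose the first fails with $\delta=1/j$, for data $(w,x,r)$ depending on $j$.
Let $\rho(z)$ be the largest $\rho\le r/4$ with $\int_{B_\rho(z)}\Theta\le\varepsilon_0$.
This is a positive $1$-Lipschitz function.
Let $z_j$ maximise
\[
	\frac{3r/4-d(x,z)}{\rho(z)}
\]
over the closed ball of radius $3r/4$ about $x$.
Call the maximum $K_j$, and put $\rho_j=\rho(z_j)$.
Then $K_j\ge j/4$ and $\rho_j\le3r/j$.
So for large $j$ we have $\int_{B_{\rho_j}(z_j)}\Theta=\varepsilon_0$, while
$\rho\ge\rho_j/2$ on the ball of radius $K_j\rho_j/2$ about $z_j$.

Rescale at $(z_j,\rho_j)$.
The $L^p$ norm of the rescaled $N(w)$ is at most $A(\rho_j/r)^{4-4/p}$, which tends to zero.
By Lemma \ref{Lsmall} the rescaled functions, minus constants, are bounded in
$W^{4,p}_{\mathrm{loc}}(\R^4)$.
A subsequence converges weakly in this space and strongly in $W^{2,2}_{\mathrm{loc}}$.
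The limit solves $N=0$ and has $\int_{\R^4}\Theta\le A$ and
$\int_{B_1}\Theta=\varepsilon_0$.
This contradicts Lemma \ref{Lliouville}.
\end{proof}

The global form of this estimate is linear in $N(w)$.

\begin{cor}
\label{Celliptic}
Suppose $w\in C^\infty(M)$ and $X\le A$. Then
\begin{equation}
\label{Eelliptic}
	\nm{w-\ow}_{W^{4,2}}+\nm{\Theta}_2 \le C(A)\big(1+\nm{N(w)}_2\big)\,.
\end{equation}
If also $\nm{N(w)}_{4/3}\le A$, then $\nm{w-\ow}_\infty\le C(A)$.
\end{cor}
\begin{proof}
We may assume $A\ge1$.
Proposition \ref{Plocal} applies at every point with $p=2$ and
$r=r_0(1+\nm{N(w)}_2)^{-1/2}$.
So \eqref{Esmall2} holds on every ball of radius $\delta r$.
Summing over a covering with bounded overlap,
\[
	\nm{\Theta}_2^2 \le C\big(1+\nm{N(w)}_2^2+(\delta r)^{-4}A\big) \le C(A)\big(1+\nm{N(w)}_2\big)^2\,.
\]
Now \eqref{ENrough} bounds $\nm{\Delta^2w}_2$, and \eqref{Eelliptic} follows.
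For the last statement use Proposition \ref{Plocal} with $p=\frac43$ and $r=r_0$.
\end{proof}

We return to the flow and estimate its velocity through
\[
	Y=\int\big(N(w)+U_0\big)^2=\int U_g^2\,e^{8w}\,.
\]
The conjugation by $e^{2w}$ in the next proof is due to Brendle \cite[Section 4]{Br03}.

\begin{lem}
\label{LY}
Suppose $w$ is a smooth determinant flow. At any time when $X\le A$,
\[
	Y' \le C(A)\,(\kappa^2+D)(1+Y)\,.
\]
\end{lem}
\begin{proof}
Let $f=e^{2w}U_g$.
Then $\nm f_2^2=\kappa^2+D$, $N(w)+U_0=e^{2w}f$ and $w_t=\kappa-e^{-2w}f$.
As $\cB_w$ annihilates constants,
\[
	Y' = -2\cB_w(e^{-2w}f,e^{2w}f)\,.
\]
Put $\omega=(1+\Theta)^{1/2}$. We have
\begin{align*}
	e^{\mp2w}|\nabla(e^{\pm2w}f)| &\le C\big(|\nabla f|+\omega^{1/2}|f|\big)\,,\\
	|e^{\mp2w}\Delta(e^{\pm2w}f)-\Delta f| &\le C\big(\omega^{1/2}|\nabla f|+\omega|f|\big)\,.
\end{align*}
The exponential factors cancel in each term of \eqref{EB}, so
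\begin{align*}
	Y' &\le -(a+b)\nm{\Delta f}_2^2+C\int\omega|\nabla f|^2+\omega^2f^2
	\\&\le -c\nm f_{W^{2,2}}^2+C\nm\omega_4\nm{\nabla f}_{8/3}^2+C\nm\omega_4^2\nm f_4^2\,.
\end{align*}
The Gagliardo--Nirenberg inequalities give
\[
	\nm{\nabla f}_{8/3}^2\le C\nm f_2^{1/2}\nm f_{W^{2,2}}^{3/2}
	\qquad\text{and}\qquad
	\nm f_4^2\le C\nm f_2\nm f_{W^{2,2}}\,.
\]
Young's inequality then yields $Y'\le C\nm\omega_4^4\nm f_2^2$.
Finally $\nm\omega_4^4\le C(A)(1+Y)$ by \eqref{Eelliptic}.
\end{proof}

Together these results give a smoothing estimate that depends on the initial metric
only through its energy and entropy.

\begin{prop}
\label{Psmooth}
Suppose $w$ is a smooth determinant flow on $[0,T)$, $T<\infty$, with $\cE(0)\le A$ and
$H(0)\le A$.
For $\tau\in(0,T)$ and $k\in\N$ we have
\[
	\nm{w(t)}_{C^k}\le C(k,A,\tau,T)\qquad\text{for all }t\in[\tau,T)\,.
\]
\end{prop}
\begin{proof}
Proposition \ref{Pentropy} bounds $X$, $|\ow|$ and $\int_0^TD$.
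Choose $t_0\in(0,\tau/2)$ with $D(t_0)\le C$.
At this time H\"older's inequality and \eqref{Eadams} give
\[
	\nm{N(w)+U_0}_{4/3} \le \nm{e^{2w}U_g}_2\nm{e^{2w}}_4 \le C\,.
\]
By Corollary \ref{Celliptic} we have $\nm{w(t_0)}_\infty\le C$, and so
$Y(t_0)\le C(\kappa^2+D(t_0))\le C$.
Lemma \ref{LY} and Gronwall's inequality bound $Y$ on $[t_0,T)$.
By \eqref{Eelliptic}, $\nm w_{W^{4,2}}$ is bounded there, and hence so is $\nm{w_t}_2$.

It follows that $w$ is bounded in $W^{2,q}$ for every $q<\infty$ and is uniformly
H\"older continuous in space and time.
By \eqref{EN} the flow has the form
\[
	w_t+(a+b)e^{-4w}\Delta^2w = G(x,w,\nabla w,\nabla^2w)\,,
\]
with $G$ smooth, and polynomial in $(\nabla w,\nabla^2w)$.
The right hand side is bounded in every $L^q$.
Interior parabolic $L^q$ estimates bound $\nabla^2w$ in a parabolic H\"older space, and
Schauder estimates then bound all derivatives for $t\ge\tau$.
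\end{proof}

In particular the maximal time cannot be finite, which is the first part of Theorem \ref{T1}.

\begin{cor}
\label{Cglobal}
Every smooth determinant flow extends to $[0,\infty)$.
\end{cor}

\section{Global analysis}
\label{Sglobal}

Because of Proposition \ref{Psmooth}, convergence requires control of the entropy only
along a sequence of times.

\begin{prop}
\label{Pconv}
Suppose $g$ is a determinant flow with $\cE_\infty=\lim_{t\to\infty}\cE(g(t))>-\infty$.
Suppose there are times $t_j\to\infty$ and conformal diffeomorphisms $\Phi_j$ of
$(M,g_0)$, preserving $\cE$, such that $H(\Phi_j^*g(t_j))$ is bounded.
Then $g(t)$ converges in $C^\infty$ to a metric with $U=\kappa$.
\end{prop}
\begin{proof}
The metrics $e^{2w_j(t)}g_0=\Phi_j^*g(t_j+t)$ are determinant flows.
By Proposition \ref{Psmooth} a subsequence converges smoothly on $M\times[1,3]$.
By \eqref{Ediss} the limit $w_*$ is independent of time, with $U=\kappa$ and
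$\cE(w_*)=\cE_\infty$.

The $L^2$-gradient of $\cE(w)-\frac\kappa4\log\int e^{4w}$ is a real analytic map from
$W^{4,2}$ to $L^2$.
It vanishes at $w_*$, where its derivative is self-adjoint and is the sum of
$(a+b)\Delta^2$ and a compact operator.
The {\L}ojasiewicz--Simon inequality \cite{Simon,Chill} therefore provides $\sigma>0$ and
$\vartheta\in(0,\frac12]$ such that
\begin{equation}
\label{ELS}
	|\cE(w)-\cE_\infty|^{1-\vartheta}\le CD^{1/2}
\end{equation}
for all unit volume $w$ with $\nm{w-w_*}_{W^{4,2}}<\sigma$.

For large $j$ let $[1,T_j)$, with $T_j>3$, be the maximal interval on which $w_j$ lies in
this neighbourhood.
The entropy is uniformly bounded there.
Proposition \ref{Psmooth}, started at time $t-1$, thus bounds $\nm{w_j(t)}_{C^k}$ for
$t\in[2,T_j)$, independently of $j$ and $t$.
From \eqref{Ediss} and \eqref{ELS},
\[
	\int_1^{T_j}\nm{\partial_tw_j}_2\,dt \le C\int_1^{T_j}D^{1/2}\,dt
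	\le C\big(\cE(w_j(1))-\cE_\infty\big)^\vartheta \to 0\,.
\]
By interpolation $\nm{w_j-w_*}_{W^{4,2}}\le\sigma/2$ on $[2,T_j)$ for large $j$, and so
$T_j=\infty$.
Fix one such $j$.
Then $w_j(t)$ has finite length in $L^2$ and is bounded in every $C^k$.
It converges smoothly, and by \eqref{Ediss} the limit has $D=0$.
The same is then true of $g(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
It remains to prove convergence.
Note that $8\pi^2\gamma_2=16\pi^2a$.

{\bf Case $\kappa<16\pi^2a$.}
As in \cite{CY}, inequality \eqref{Eadams} gives
$\kappa\ow\ge-\frac{\kappa_+}{32\pi^2}\nm{\Delta w}_2^2-C$.
In \eqref{Eenergy} this replaces $a$ by a smaller positive number, so the proof of
\eqref{Ecoercive} yields
\begin{equation}
\label{Esub}
	\cE\ge cX-C\,.
\end{equation}
Along the flow $\cE$ is then bounded below and $X$ is bounded.
By \eqref{Eadams} and $\ow\le0$ we have $H\le\int e^{5w}\le C$.
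Apply Proposition \ref{Pconv} with $\Phi_j$ the identity.

{\bf Case of the sphere.}
We may take $g_0$ to be round, and $\kappa=16\pi^2a$.
Let $\Phi$ be an orientation preserving M\"obius transformation.
The $U$-curvature is natural, so $\cE(\Phi^*g)-\cE(g)$ is independent of $g$.
It vanishes at $g_0$, because $\Phi^*g_0$ is joined to $g_0$ by a path of critical metrics.
Thus $\Phi$ preserves $\cE$.
By the usual centre of mass normalisation (see \cite{BCY}), every conformal metric has a
pullback with $\int x\,dv_g=0$, where $x\in\Sp^4\subset\R^5$.
By Proposition \ref{Pconv} it suffices to prove \eqref{Esub} for these balanced metrics.

We use the localisation argument of Aubin \cite{Aubin} and Chen--Li \cite{CL}.
Cover $\Sp^4$ by finitely many caps of angular radius $\frac1{100}$.
One of them, with centre $p$, has $g$-volume at least $c$.
Balancing forces $\{x\cdot p\le\frac12\}$ to have volume at least $\frac13$, so some cap
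meeting this set also has volume at least $c$.
Take cutoffs $\eta_1,\eta_2$, equal to one on these two caps and with disjoint supports.
For one of the functions $\phi=\eta_i(w-\ow)$ we have
$\nm{\Delta\phi}_2^2\le\frac34\nm{\Delta w}_2^2+C\nm{\nabla w}_2^2$.
Since $\int e^{4\phi}\ge ce^{-4\ow}$ and $|\overline\phi|\le C\nm{\nabla w}_2$,
inequality \eqref{Eadams} gives
\[
	\kappa\ow \ge -\frac{3a}8\nm{\Delta w}_2^2-C\nm{\nabla w}_2^2-C\,.
\]
This implies \eqref{Esub} as before.
\end{proof}

\section{Rescaling in the supercritical range}
\label{Sresc}

Throughout this section $\gamma_2\ge6\gamma_3$, that is $2a\ge b$, and $\kappa>0$.
Set
\[
	m_0=\frac{16\pi^2a}{\kappa}\,.
\]
We show that along a sequence with $D\to0$, volume can concentrate only in multiples of
$m_0$.
For exact solutions, and for errors that are small in $C^1$, such a quantisation is due
to Esposito--Malchiodi \cite[Theorem 1.1]{EM}.
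The flow supplies errors that are small only in $L^2(dv_g)$, so we must allow for
clusters of bubbles and examine the necks between them.
The scheme is that of Li--Shafrir \cite{LS}; for $\gamma_3=0$ see \cite{Mal,FR}.
From \cite[Theorem 2.4]{EM} we quote the following: if $\gamma_2/\gamma_3>\frac32$ and
$w\in C^\infty(M)$ has $\nm{N(w)}_1\le A$, then
\begin{equation}
\label{EBMO}
	\inf_{c\in\R}\ r^{-4}\int_{B_r(x)}(w-c)^4\le C(A)
\end{equation}
for all $x\in M$ and all $r$ below the injectivity radius.

\begin{lem}
\label{Lvol}
There are $\varepsilon_1,C>0$ such that the following holds.
Suppose $g$ has unit volume, $D\le1$, $r\le r_0$, and $B_{3r}(x)$ has $g$-volume at most
$\varepsilon_1$.
Then $re^w\le4$ on $B_{2r}(x)$, and $[w]_{2,x,r}\le C$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}
\label{Econd}
	\rho\le r_0\ \text{ and }\ \rho e^w\le4\text{ on }B_{2\rho}(z)
	\qquad\Longrightarrow\qquad [w]_{2,z,\rho}\le C\,.
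\end{equation}
Since $D\le1$ we have $\nm{N(w)}_1\le C$ and $\rho^2\nm{N(w)}_{L^2(B_{2\rho}(z))}\le C$.
Rescale at $(z,\rho)$.
By \eqref{EBMO} there is a $c$ for which $v=\tilde w-c$ is bounded in $L^4(B_2)$.
Test \eqref{Eweak} with $\eta^4v$, where $\eta$ is a cutoff supported in $B_2$ and equal
to one on $B_{3/2}$.
The principal term is
\[
	\int\eta^4\big((a+b)(\Delta v)^2+3b\Delta v\,|\nabla v|^2+2b|\nabla v|^4\big)\,,
\]
which is positive definite as $8a>b$.
By Young's inequality the other terms are bounded by half of it plus $C\int_{B_2}(1+v^4)$.
So $\int_{B_{3/2}}(\Delta v)^2+|\nabla v|^4\le C$, whence $\int_{B_\rho(z)}\Theta\le C$.
Proposition \ref{Plocal} now gives \eqref{Econd}.

Let $z$ maximise $(3r-d(x,z))e^{w(z)}$ on $B_{3r}(x)$, and suppose the maximum is at
least $4$.
With $\rho=e^{-w(z)}$ we have $B_{2\rho}(z)\subset B_{3r}(x)$, and $\rho e^w\le2$ on
$B_{2\rho}(z)$.
By \eqref{Econd}, $\rho e^w\ge c$ on $B_{\rho/2}(z)$, so this ball has a definite
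$g$-volume.
For small $\varepsilon_1$ this is impossible.
Hence the maximum is less than $4$, and \eqref{Econd} applies at $(x,r)$.
\end{proof}

Let $g_j=e^{2w_j}g_0$ have unit volume and $D(g_j)\to0$, and write $\mu_j=dv_{g_j}$.
A \emph{limit measure} is a weak limit $\mu$ of a subsequence of the $\mu_j$, taken
either on $M$, or on $\R^4$ after rescaling at points $(x_j,r_j)$ with $r_j\to0$.
Lemma \ref{Lvol} has the following consequences.
Every atom of $\mu$ has mass at least $\varepsilon_1$.
Away from the finitely many atoms, a subsequence of the (rescaled) $w_j$ converges, after
subtracting constants, weakly in $W^{4,2}_{\mathrm{loc}}$ to a function $u$.
On that connected set $\mu$ has density $\beta e^{4u}$ for a constant $\beta\ge0$.
Since $(U_{g_j}-\kappa)\,dv_{g_j}\to0$ in total variation, on $\R^4$ we have
\begin{equation}
\label{Elimit}
	\cL_u(\phi)=\kappa\int\phi\,d\mu
\end{equation}
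for each test function $\phi$ that is constant near every atom.
By \eqref{EN} and elliptic regularity $u$ is smooth away from the atoms.
It also inherits the scale invariant bound of Lemma \ref{Lvol} wherever $\mu$ has small mass.

To describe the necks, suppose $N(u)=0$ on $\R^4\setminus\{0\}$, and call $\cL_u(\chi)$
the \emph{flux} of $u$.
The function $-\alpha\log|y|$ has $J=\alpha(\alpha-2)|y|^{-2}$.
Using $\Delta|y|^{-2}=-4\pi^2\delta_0$ and $\dv(|y|^{-4}y)=2\pi^2\delta_0$, we see that it
is a solution with flux
\[
	\Lambda(\alpha)=4\pi^2\big(2a\alpha+b\alpha(\alpha-1)(\alpha-2)\big)\,.
\]
Since $\Lambda'=4\pi^2(2a-b+3b(\alpha-1)^2)$, the map $\Lambda$ is an increasing bijection
of $\R$.
Note that $\Lambda(2)=\kappa m_0$.
The next lemma rests on the convexity of the functional for $\gamma_2\ge6\gamma_3$
(compare \cite{CY,EM}).

\begin{lem}
\label{Lcone}
Suppose $u$ is smooth on $\R^4\setminus\{0\}$, with $N(u)=0$ and
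$\sup_{R>0}\int_{A_R}\Theta<\infty$.
If $u$ has flux $\Lambda(\alpha)$, then $u+\alpha\log|y|$ is constant.
\end{lem}
\begin{proof}
The Hessian of $\phi$ in the metric $e^{2v}|dy|^2$ is
\[
	\cH_v\phi=\nabla^2\phi-dv\otimes d\phi-d\phi\otimes dv+\ip{\nabla v}{\nabla\phi}I\,.
\]
Its Euclidean trace is $\Delta\phi+2\ip{\nabla v}{\nabla\phi}$, and
\[
	|\cH_v\phi|^2-\tfrac12(\tr\cH_v\phi)^2-\tfrac12(\Delta\phi)^2
	= |\nabla^2\phi|^2-(\Delta\phi)^2-2\ip{\nabla v}{\nabla|\nabla\phi|^2}+2|\nabla v|^2|\nabla\phi|^2\,.
\]
Let $\nabla\psi$ have compact support in $\R^4\setminus\{0\}$.
Polarising this identity and integrating by parts, we rewrite \eqref{EB} as
\begin{equation}
\label{Econvex}
	\cB_v(\phi,\psi)=\int\Big(a-\frac b2\Big)\Delta\phi\,\Delta\psi
	+b\ip{\cH_v\phi}{\cH_v\psi}+\frac b2\tr\cH_v\phi\,\tr\cH_v\psi\,.
\end{equation}
Put $v_0=-\alpha\log|y|$, $z=u-v_0$ and $v_\theta=v_0+\theta z$.
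Each such $\psi$ is the sum of a constant, a multiple of $\chi$, and a test function on
$\R^4\setminus\{0\}$.
Since $u$ and $v_0$ are solutions with the same flux,
\begin{equation}
\label{Ediff}
	\int_0^1\cB_{v_\theta}(z,\psi)\,d\theta=\cL_u(\psi)-\cL_{v_0}(\psi)=0\,.
\end{equation}
We have $\cH_{v_\theta}z=\cH_{v_0}z-\theta(2dz\otimes dz-|\nabla z|^2I)$, and the tensor in
brackets has norm $2|\nabla z|^2$.
Therefore
\[
	\int_0^1|\cH_{v_\theta}z|^2\,d\theta\ge c\big(|\cH_{v_0}z|^2+|\nabla z|^4\big)\,.
\]
Let $c_R$ be the mean of $z$ over $A_R$, and let $n(R)=\nm{z(R\,\cdot)-c_R}_{W^{2,2}(A_1)}$.
By hypothesis $n$ is bounded.
For $2\rho<R$, let $\psi$ equal $z$ on $B_R\setminus B_{2\rho}$, equal
$c_R+\chi_R(z-c_R)$ outside $B_R$, and equal $c_\rho+(1-\chi_\rho)(z-c_\rho)$ in $B_{2\rho}$.
Then \eqref{Econvex} and \eqref{Ediff} give
\[
	\int_{B_R\setminus B_{2\rho}}|\cH_{v_0}z|^2+|\nabla z|^4\le C\big(n(\rho)+n(R)\big)\,.
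\]
So the integrand is integrable on $\R^4\setminus\{0\}$.
As $|\nabla^2z|\le|\cH_{v_0}z|+C|y|^{-1}|\nabla z|$, it follows that $n(R)\to0$ both as
$R\to0$ and as $R\to\infty$.
The same inequality now shows that $\nabla z=0$.
\end{proof}

A Pohozaev identity, as in \cite{EM}, determines the volume of a single bubble.

\begin{lem}
\label{Lbubble}
Suppose $\mu\ne0$ is a limit measure on $\R^4$ without atoms. Then $\mu(\R^4)=m_0$.
\end{lem}
\begin{proof}
Adding a constant to $u$, we have $\mu=e^{4u}dy$ and $N(u)=\kappa e^{4u}$ on $\R^4$.
Let $m=\mu(\R^4)\le1$, and define $\alpha>0$ by $\Lambda(\alpha)=\kappa m$.
The mass outside $B_R$ tends to zero as $R\to\infty$.
So by Lemma \ref{Lvol}, \eqref{Elimit} and Lemma \ref{Lcone}, the functions $u(R\,\cdot)$
converge modulo constants to $-\alpha\log|y|$, strongly in
$W^{2,2}_{\mathrm{loc}}(\R^4\setminus\{0\})$.

Let $h=y\cdot\nabla u$ and $\ell=\frac a2(\Delta u)^2+\frac b2J^2$.
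By scale invariance the integrand of $\cL_u(h)$ is $\dv(\ell y)$.
Testing the equation with $\chi_Rh$ gives
\begin{multline*}
	\int-\ell\,y\cdot\nabla\chi_R+(a\Delta u+bJ)\big(2\ip{\nabla\chi_R}{\nabla h}+h\Delta\chi_R\big)
	+2bJh\ip{\nabla u}{\nabla\chi_R}
	\\= -\kappa\int\Big(\chi_R+\frac14y\cdot\nabla\chi_R\Big)e^{4u}\,.
\end{multline*}
The left hand side is a scale invariant integral over $A_R$.
Letting $R\to\infty$ we obtain
\[
	\pi^2\alpha^2\big(4a+b(\alpha-2)^2\big)-\alpha\Lambda(\alpha)=-\Lambda(\alpha)\,.
\]
This rearranges to $\alpha(\alpha-2)\big(4a+b+3b(\alpha-1)^2\big)=0$.
Hence $\alpha=2$ and $m=m_0$.
\end{proof}

Next we show that volume decays geometrically along any neck that surrounds a bubble.

\begin{lem}
\label{Lneck}
There is a $\delta\in(0,\frac14)$ such that the following holds.
Suppose $g$ has unit volume, $D\le\delta$ and $r\le\delta^2$, and that for balls with a
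common centre $\nu=dv_g$ satisfies
\[
	\nu(B_{r/\delta}\setminus B_{\delta r})\le\delta\qquad\text{and}\qquad\nu(B_r)\ge m_0-\delta\,.
\]
Then $\nu(B_{4r}\setminus B_{2r})\le\frac12\nu(B_{2r}\setminus B_r)$.
\end{lem}
\begin{proof}
Otherwise take counterexamples with $\delta_j\to0$, and rescale at their centres and radii.
A limit measure is supported at the origin, with mass at least $m_0$.
By Lemma \ref{Lvol} and \eqref{Elimit}, the limit $u$ satisfies the hypotheses of Lemma
\ref{Lcone} with flux at least $\Lambda(2)$.
So $u=-\alpha\log|y|+c$ with $\alpha\ge2$.
The convergence is locally uniform away from the origin, so the ratio of the two volumes
tends to $2^{4-4\alpha}\le\frac1{16}$.
This is a contradiction.
\end{proof}

\begin{cor}
\label{Catomic}
A limit measure with an atom of mass at least $m_0$ is purely atomic.
\end{cor}
\begin{proof}
Centre the balls at the atom.
For each small $\rho$, Lemma \ref{Lneck} applies to $g_j$ at the corresponding radius when
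$j$ is large.
In the limit $\mu(B_{4\rho}\setminus B_{2\rho})\le\frac12\mu(B_{2\rho}\setminus B_\rho)$.
Iterating inwards and using that $\mu$ is finite, all small annuli have measure zero.
Thus $\beta=0$.
\end{proof}

We can now prove the compactness statement needed for the flow.

\begin{prop}
\label{Pcompact}
Suppose $\kappa\notin16\pi^2a\N$, and that $g_j=e^{2w_j}g_0$ have unit volume and
$D(g_j)\to0$.
Then $\sup_Mw_j$ is bounded along a subsequence.
\end{prop}
\begin{proof}
We claim that every atom of every limit measure has mass $m\in m_0\N$.
Let $\delta$ be as in Lemma \ref{Lneck} and $\delta'=\frac14\min\{\delta,\varepsilon_1\}$.
We prove the claim for $m\le k\delta'$ by induction on $k$.
For $k=1$ there are no such atoms.

Consider an atom of mass $m\le k\delta'$.
By a diagonal argument there are, along a subsequence, points $p_j\in M$ and radii
$R_j\to0$ with
\[
	\mu_j(B_{\lambda R_j}(p_j))\to m\qquad\text{for every }\lambda>0\,.
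\]
Among the balls of mass $m-\delta'$ with centre in the closure of $B_{R_j}(p_j)$, choose
one of least radius, $B_{\rho_j}(q_j)$.
Then $\rho_j/R_j\to0$ and $d(p_j,q_j)/R_j\to0$, so we may replace $p_j$ by $q_j$ above.
Rescale at $(q_j,\rho_j)$ to obtain a limit measure $\mu'$, of total mass
$m'\in[m-\delta',m]$.

By the choice of $\rho_j$, each atom of $\mu'$ has mass at most $m-\delta'$.
By induction its mass lies in $m_0\N$.
If $\mu'$ has an atom, Corollary \ref{Catomic} gives $m'\in m_0\N$.
If it has none, Lemma \ref{Lbubble} gives $m'=m_0$.

It remains to see that $m=m'$.
Take $K$ so large that $B_{\delta K}$ contains the atoms of $\mu'$ and
$\mu'(B_{\delta K})>m'-\delta'$.
For large $j$, all $r\in[K\rho_j,R_j]$, and balls centred at $q_j$,
\[
	\mu_j(B_{r/\delta}\setminus B_{\delta r})\le3\delta'\qquad\text{and}\qquad
	\mu_j(B_r)\ge m_0-\delta'\,.
\]
We apply Lemma \ref{Lneck} on dyadic annuli and sum, finding
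\[
	\mu_j(B_{R_j}\setminus B_{K\rho_j})\le2\mu_j(B_{2K\rho_j}\setminus B_{K\rho_j})\,.
\]
Hence $m\le\mu'(B_K)+2\mu'(A_K)$.
Letting $K\to\infty$ gives $m=m'$, and the claim is proved.

Now let $\mu$ be a limit measure on $M$.
If it had an atom, the claim and Corollary \ref{Catomic} would give $1\in m_0\N$, contrary
to hypothesis.
So it has none, and Lemma \ref{Lvol} bounds $w_j$ from above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose $\cE$ is bounded below along the flow.
By \eqref{Ediss} there are $t_j\to\infty$ with $D(t_j)\to0$.
Since $H\le\sup_Mw$, Propositions \ref{Pcompact} and \ref{Pconv} give convergence.

Next, there exist $E_*\in\R$ and $c>0$ such that every unit volume metric with
$\cE\le E_*$ has $D\ge c$.
If not, some sequence would have $\cE\to-\infty$ and $D\to0$.
Proposition \ref{Pcompact} would bound $H$ along a subsequence, contradicting Lemma
\ref{Lstatic}.
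So once a flow reaches the level $E_*$ it satisfies $\cE'\le-c$ from then on.
This proves the dichotomy.

Finally we check that $\{\cE\le E_*\}$ is non-empty, using the standard bubbles.
Fix $x\in M$, and let $\zeta$ be a smooth function that equals $d(x,\cdot)^2$ near $x$ and
is positive elsewhere.
Let $w_\lambda=\log\frac{\lambda}{1+\lambda^2\zeta}+c_\lambda$, where $c_\lambda=O(1)$ is
chosen to give unit volume.
As $\lambda\to\infty$,
\[
	\int(\Delta w_\lambda)^2=32\pi^2\log\lambda+O(1)\,,\qquad
	\int J^2+|\nabla w_\lambda|^2=O(1)\,,\qquad
	\int U_0w_\lambda=-\kappa\log\lambda+O(1)\,.
\]
Therefore $\cE(w_\lambda)=(16\pi^2a-\kappa)\log\lambda+O(1)\to-\infty$.
\end{proof}

\appendix

\section{Local regularity}
\label{Sapp}

Here we prove the small energy estimate used in Section \ref{Sfund}.
It depends only on \eqref{ENrough}.

\begin{lem}
\label{Lsmall}
There are $\varepsilon_0\in(0,1)$ and $C>0$ such that the following holds.
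Suppose $w$ is smooth, $r\le r_0$ and $\int_{B_r(x)}\Theta\le\varepsilon_0$.
Then for $p\in\{\frac43,2\}$
\begin{equation}
\label{Esmall1}
	[w]_{p,x,r}\le C\big(1+r^{4-4/p}\nm{N(w)}_{L^p(B_r(x))}\big)\,,
\end{equation}
and
\begin{equation}
\label{Esmall2}
	\int_{B_{r/2}(x)}\Theta^2\le C\int_{B_r(x)}\big(1+N(w)^2+r^{-4}\Theta\big)\,.
\end{equation}
\end{lem}
\begin{proof}
Rescale at $(x,r)$, and denote the rescaled quantities by $\tilde N$ and $\tilde\Theta$.
Let $z$ be $\tilde w$ minus its mean over $B_1$, and let
$\theta=(\int_{B_1}\tilde\Theta)^{1/4}\le1$.
Then $\nm z_{W^{2,2}(B_1)}\le C\theta$.
On $B_\rho$ with $\frac12\le\rho\le1$, the Gagliardo--Nirenberg inequalities give
\[
	\nm z_{W^{2,2p}}^2\le C\nm z_{W^{2,2}}\nm z_{W^{4,p}}
	\qquad\text{and}\qquad
	\nm{\nabla z}_{4p}^4\le C\nm{\nabla z}_4^3\nm z_{W^{4,p}}\,.
\]
Writing $F(\rho)=\nm z_{W^{4,p}(B_\rho)}$, we deduce
\begin{equation}
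\label{EGN}
	\nm{\tilde\Theta}_{L^p(B_\rho)}\le C\theta F(\rho)\,.
\end{equation}
By \eqref{ENrough} we have $|\Delta^2z|\le C(|\tilde N|+r^4+\tilde\Theta)$.
The interior $L^p$ estimate for $\Delta^2$ thus gives, for $\frac12\le\rho<\rho'\le1$,
\[
	F(\rho)\le C\theta F(\rho')+C\big(\nm{\tilde N}_{L^p(B_1)}+r^4\big)+C(\rho'-\rho)^{-4}\theta\,.
\]
Choose $\varepsilon_0$ so that $C\theta\le\frac1{32}$, and iterate along $\rho_k=1-2^{-k}$.
As $F(1)<\infty$, we find
\[
	F(\tfrac12)\le C\big(\nm{\tilde N}_{L^p(B_1)}+r^4+\theta\big)\,.
\]
This proves \eqref{Esmall1}.
For $p=2$ we substitute in \eqref{EGN} to get
\[
	\nm{\tilde\Theta}_{L^2(B_{1/2})}^2\le C\big(\nm{\tilde N}_{L^2(B_1)}^2+r^8+\theta^4\big)\,.
\]
Division by $r^4$ gives \eqref{Esmall2}.
\end{proof}

\end{document}
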